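\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Rex}{Rex}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ot}{\otimes}
\newcommand{\M}{\mathrm{M}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bG}{\mathbf{G}}
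\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bp}{\dot{\mathbf{p}}}
\newcommand{\Ce}{\mathbb{C}_\epsilon}

\title[]{Module categories over small quantum groups and the quantum Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the indecomposable exact module categories over the small quantum group, in every Dynkin type. The result covers the log-modular quantum groups at even order roots of unity, as well as Lusztig's Hopf algebras at odd order. Two copies of the Frobenius dual group act on the set of module categories. We show that there are finitely many orbits, indexed by a Lagrangian lattice together with a set of linked simple roots. We also show that every simple commutative algebra is conjugate to one which is coinduced from a parabolic. Both statements follow from a Nullstellensatz for commutative algebras over the divided power quantum group. A few small orders of the parameter are excluded, by a bound which does not depend on the rank.
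\end{abstract}

\maketitle

\section{Introduction}

Our aim is to classify the module categories over small quantum groups. The case of $\mathfrak{sl}_2$ indicates what kind of answer one can hope for.

For the semisimplified category of quantum $\mathfrak{sl}_2$-representations, the module categories, or ``quantum subgroups'', are indexed by the ADE Dynkin diagrams \cite{KO,Ost}. In higher rank this problem has many exceptional solutions, and complete lists exist only in small rank (see \cite{Gan}). For the non-semisimple category $\rep u_q(\mathfrak{sl}_2)$, at odd order $q$, the exact module categories instead occur in continuous families. These were listed in \cite{Mom,NSS}. We know of no such list in any other Dynkin type, or at even order.

We show that in all types the continuous parameters come from the quantum Frobenius. Once they are removed one is left with a finite problem about lattices, and there are no exceptional solutions.

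Let $G$ be an almost simple group with character lattice $X$, let $q$ be a root of unity, and let $l$ be the order of $q^2$. At even order $q$, Negron \cite{Neg} constructs a finite, non-degenerate, braided tensor category
\[
\cC=(\rep G_q)_{G^\vee}\simeq\rep u_q^{\M}(G)
\]
by de-equivariantizing along the quantum Frobenius. At odd order the same procedure returns $\rep u_q(\mathfrak g)$. We treat both cases, under the hypotheses of \cite{Neg} recalled in Section \ref{sect:kernel}, and we assume throughout that
\begin{equation}\label{eq:l}
l\geq 2\text{ in type }A_1,\quad l\geq 4\text{ in the other simply-laced types},\quad l\geq 8\text{ otherwise}.
\end{equation}

The dual group $G^\vee$ has character lattice
\[
X^{\M}=\{\lambda\in X: q^{2(\lambda,\mu)}=1\text{ for all }\mu\in X\},
\]
and it acts on $\cC$. Hence $G^\vee\times G^\vee$ acts on the Drinfeld center $Z(\cC)=\cC\boxtimes\cC^{\mathrm{rev}}$. Through the center it acts on the set of module categories (Proposition \ref{prop:lag}).

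\begin{definition}
A \emph{Lagrangian lattice} is a lattice $X^{\M}\oplus X^{\M}\subset\Lambda\subset X\oplus X$ such that $[\Lambda:X^{\M}\oplus X^{\M}]=[X:X^{\M}]$, and $q^{(\lambda,\lambda)}=q^{(\mu,\mu)}$ for all $\lambda\oplus\mu$ in $\Lambda$. A \emph{link} of $\Lambda$ is a pair of simple roots $\alpha,\beta$ with $\alpha\oplus\beta\in\Lambda$.
\end{definition}

\begin{theorem}[\S\ref{sect:proofs}]\label{thm:modules}
The orbits of $G^\vee\times G^\vee$ on the set of equivalence classes of indecomposable exact $\cC$-module categories are in bijection with the pairs $(\Lambda,S)$, where $\Lambda$ is a Lagrangian lattice and $S$ is any set of links of $\Lambda$. In particular there are finitely many orbits.
\end{theorem}

The bijection is explicit. In Section \ref{sect:standard} we present a commutative algebra $A(\Lambda,S)$ in $\cC\boxtimes\cC^{\mathrm{rev}}$ by generators and relations. The tensor product functor sends it to an algebra in $\cC$. The modules over any simple quotient of that algebra form a module category in the orbit labeled $(\Lambda,S)$.

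We obtain the commutative algebras in $\cC$ as well. Consider a lattice $X^{\M}\subset\Lambda\subset X$ and a set $\Sigma$ of simple roots such that
\begin{equation}\label{eq:par}
q^{(\lambda,\lambda)}=1\quad\text{and}\quad q^{2(\alpha,\lambda)}=1\qquad\text{for all }\lambda\in\Lambda,\ \alpha\in\Sigma .
\end{equation}
Take the parabolic subalgebra generated by all $F_\alpha$, and by the $E_\alpha$ with $\alpha\in\Sigma$. Let these generators act by zero on the twisted group algebra $\Ce[\Lambda]$ of Section \ref{sect:lattices}. Write $B(\Lambda,\Sigma)$ for the coinduction of this algebra to the small quantum group.

\begin{theorem}[\S\ref{sect:proofs}]\label{thm:algebras}
Each $B(\Lambda,\Sigma)$ is a simple commutative algebra in $\cC$. Every simple commutative algebra in $\cC$ is $G^\vee$-conjugate to one of these.
\end{theorem}

Both theorems are deduced from a statement about the big quantum group, Theorem \ref{thm:null}. It says that every nonzero commutative algebra of countable dimension in $\Rep(G_q\times G_{q^{-1}})$ maps to one of the algebras $A(\Lambda,S)$.

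The proof has three steps. We first map the algebra to a module algebra $R$ over the small Borel whose homogeneous invariants are invertible. If $R$ is not as large as possible, then coinduction to a minimal parabolic followed by a braid group operator produces a larger one. Finally, once $R$ is as large as possible, coinduction to the divided power Borel removes its continuous parameters.

\subsection{Relations with earlier work}

Exact module categories were introduced by Etingof and Ostrik \cite{EO}, who classified them for Taft algebras. The approach of \cite{Mom,NSS} is to list the homogeneous coideal subalgebras of a pointed Hopf algebra and then compute all of their liftings. In higher rank, Davydov, Etingof, and Nikshych \cite{DEN} determined the autoequivalences of $\rep u_q(\mathfrak g)$ at odd order. Module categories attached to Belavin--Drinfeld triples appear, in the form of twists, in \cite{EN,NegBD}.

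Theorem \ref{thm:modules} is a quantum counterpart to the description of the Lagrangian subalgebras in $\mathfrak g\oplus\mathfrak g$ by Karolinsky and Evens--Lu \cite{Kar,EL}.

Several of our ingredients have known sources.
\begin{itemize}
\item The use of reflections is modeled on Heckenberger and Schneider's analysis of coideal subalgebras \cite{HS}.
\item The links are the linking parameters of Andruskiewitsch and Schneider \cite{AS}, and the $A(\Lambda,S)$ are versions of the cleft objects in \cite{Mas}.
\item Formula \eqref{eq:F} below is an instance of the Miyashita--Ulbrich action \cite{DT}.
\item The passage to Lagrangian algebras follows \cite{DMNO}, and rests on \cite{Dav,Sh2,CSZ}.
\end{itemize}

\subsection{Relevance for logarithmic conformal field theory}

For $G=\mathrm{SL}_2$ the category $\cC$ is equivalent to the representation category of the triplet vertex algebra \cite{GN,CLR}. In higher rank one expects the same for the Feigin--Tipunin algebras; see \cite{Len} for a conditional proof. Extensions of a vertex algebra are commutative algebras in its representation category \cite{HKL,CMSY}. So, whenever such an equivalence holds, Theorem \ref{thm:algebras} lists the possible simple extensions. Similarly, Theorem \ref{thm:modules} lists the Lagrangian algebras which can serve as bulk theories. Our proofs make no use of vertex algebras.

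Two questions are not settled here. We do not treat the orders excluded by \eqref{eq:l}. Also, every Drinfeld twist of $u_q(\mathfrak g)$ defines a point in one of our orbits, but we do not determine which points arise in this way.

\section{Preliminaries}

We work over $\C$. For homogeneous vectors $v,w$ and a bicharacter $\Omega$, we abbreviate $\Omega(\deg v,\deg w)$ to $\Omega(v,w)$.

\subsection{Module categories and Lagrangian algebras}

A nonzero algebra $R$ in a finite tensor category $\cC$ is \emph{simple} if it has no proper nonzero two-sided ideals. In this case the category $\cC_R$ of $R$-modules is an indecomposable exact module category \cite{CSZ}. A \emph{Lagrangian algebra} is a simple commutative algebra in $Z(\cC)$ of Frobenius--Perron dimension $\FPdim\cC$. When $\cC$ is braided and non-degenerate we have $Z(\cC)=\cC\boxtimes\cC^{\mathrm{rev}}$ \cite{Sh1}.

\begin{proposition}\label{prop:lag}
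\begin{enumerate}
\item[(a)] The full center $\cM\mapsto Z(\cM)$ is a bijection from equivalence classes of indecomposable exact $\cC$-module categories to isomorphism classes of Lagrangian algebras. The inverse sends $A$ to $\cC_R$, for any simple quotient $R$ of the underlying algebra of $A$ in $\cC$.
\item[(b)] Suppose $\cC$ is braided and non-degenerate, and $B$ is a simple commutative algebra in $\cC$. Then the largest subobject of $Z(\cC_B)$ which lies in $\cC\boxtimes\mathbf 1$ is the algebra $B\boxtimes\mathbf 1$.
\end{enumerate}
\end{proposition}

The proof is given in Appendix \ref{sect:A}.

\subsection{The category $\cC$}\label{sect:kernel}

Let $\alpha_i$, $i\in I$, be the simple roots of $G$, and let $Q$ be the root lattice. Normalize the Killing form so that $d_i=(\alpha_i,\alpha_i)/2$ equals $1$ at short roots. We are in one of the following two situations.
\begin{itemize}
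\item \emph{Even order.} Here $q^x=\exp(\pi\sqrt{-1}\,kx/l)$, with $k$ prime to $2l\,|X/Q|$. The lattice $X$ is strongly admissible, meaning that $q^{(\lambda,\mu)}=1$ for all $\lambda,\mu\in X^{\M}$. This holds for $\mathrm{SL}_2$ at all $l$, and for every simply-connected $G$ when $4\mid l$ \cite[Lemma 3.2]{Neg}.
\item \emph{Odd order.} Here $G$ is adjoint, and $q$ has odd order $l$ prime to the $d_i$ and to the determinant of the Cartan matrix. Then $X^{\M}=lQ$ and $\cC=\rep u_q(\mathfrak g)$ \cite[\S 9]{Neg}.
\end{itemize}

Let $\Rep G_q$ be the category of locally finite $X$-graded modules over Lusztig's divided power algebra. Let $u$ be the algebra generated by the $E_i$ and $F_i$, acting on $X$-graded spaces, and let $u^\pm$ be its two halves. We use two facts.

\begin{enumerate}
\item[(N1)] The quantum Frobenius identifies $\rep G^\vee$ with the M\"uger center of $\rep G_q$. By definition, $\cC$ consists of the finitely presented $\cO(G^\vee)$-modules in $\Rep G_q$. It is a finite non-degenerate braided tensor category, and its objects are projective over $\cO(G^\vee)$ \cite[Theorem 5.3, \S 6.2, Corollaries 6.6 and 8.2]{Neg}. The group $G^\vee$ acts by twisting module structures along the translations of $\cO(G^\vee)$.
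\item[(N2)] Base change along $\cO(G^\vee)\to\cO(T^\vee)=\C[X^{\M}]$ is a braided equivalence from $\cC$ to the finitely presented $\C[X^{\M}]$-modules in $X$-graded $u$-modules. The Frobenius--Perron dimension of an object is its rank over $\C[X^{\M}]$, and $\FPdim\cC=(\dim u^+)^2[X:X^{\M}]$ \cite[Lemma 4.5, Propositions 7.3 and 10.1]{Neg}.
\end{enumerate}

\subsection{The doubled quantum group}\label{sect:double}

The bar involution and the quasi-$R$-matrix identify $(\rep G_q)^{\mathrm{rev}}$ with $\rep G_{q^{-1}}$ \cite[\S 4.1, \S 27.3]{Lus}. So
\[
\cD:=\cC\boxtimes\cC^{\mathrm{rev}}
\]
is the de-equivariantization of the representation category of $\bG_q:=G_q\times G_{q^{-1}}$, and (N1) and (N2) apply to it. Boldface symbols $\bX$, $\bX^{\M}$, $\bG^\vee$, $\bT^\vee$, $\bu$, $\bu^{\pm}$ refer to this product. We write $\bU^+$ for the positive part of its divided power algebra, and $\cO=\cO(\bG^\vee)$.

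The simple roots of $\bG$ are indexed by two copies $I\sqcup I'$ of $I$. Put $q_i=q^{d_i}$ on $I$ and $q_i=q^{-d_i}$ on $I'$, and let $l_i$ be the order of $q_i^2$. Put
\[
\Omega(\lambda\oplus\lambda',\mu\oplus\mu')=q^{(\lambda,\mu)-(\lambda',\mu')}.
\]
The element $K_i$ acts on a homogeneous vector $v$ by $\Omega(\alpha_i,v)$, and
\[
\Delta E_i=E_i\ot 1+K_i\ot E_i,\qquad \Delta F_i=F_i\ot K_i^{-1}+1\ot F_i .
\]
The braiding is
\begin{equation}\label{eq:c}
c_{M,V}(m\ot v)=\Omega(m,v)^{-1}\,\Theta(v\ot m),\qquad
\Theta=1-\sum_i(q_i-q_i^{-1})F_i\ot E_i+\cdots,
\end{equation}
where $\Theta$ lies in $\bu^-\ot\bu^+$ \cite[\S 2.5]{Neg}.

We use the following monoidal categories of $\bX$-graded modules:
\begin{itemize}
\item $\cU$, the $\bu$-modules;
\item $\cB$, the $\bu^+$-modules;
\item $\widetilde\cB$, the locally nilpotent $\bU^+$-modules;
\item $\cP_i$, the modules over the subalgebra $\bp_i$ of the modified quantum group generated by the idempotents $1_\lambda$, all of the $E_j1_\lambda$, and the $F_i1_\lambda$.
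\end{itemize}

The modified quantum group acts faithfully on the objects of $\Rep\bG_q$ \cite[\S 25.2, \S 31.2]{Lus}. So an identity between operators built from the above subalgebras can be checked in $\Rep\bG_q$. For example, take $V$ in $\Rep\bG_q$, and $M$ in $\cB$, $\cP_i$, or $\widetilde\cB$. Then \eqref{eq:c} defines a morphism $c_{M,V}$ in that same category, which is natural in $M$.

\subsection{The positive part and its dual}\label{sect:dual}

Let $\C\langle y\rangle$ be the free algebra on generators $y_i$ of degree $-\alpha_i$, for $i\in I\sqcup I'$. It is an algebra in $\widetilde\cB$, where $E_jy_i=\delta_{ij}$ and all elements of height at least $2$ annihilate $y_i$. Write $\langle x,w\rangle$ for the constant term of $x\cdot w$.

For $i\ne j$ let $s_{ij}\in\C\langle y\rangle$ be the quantum Serre element, of degree $-(1-a_{ij})\alpha_i-\alpha_j$. When $i$ and $j$ lie in different factors it is the commutator $[y_i,y_j]$. Each $s_{ij}$ is $\bU^+$-invariant, by specialization from generic $q$ \cite[\S 1.4]{Lus}.

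\begin{enumerate}
\item[(P1)] The pairing identifies $\C\langle y\rangle/(s_{ij})$ with the graded dual of $\bU^+$.
\end{enumerate}

Indeed, the dual of the divided power PBW basis is the ordinary PBW basis, up to nonzero scalars \cite[38.2.3]{Lus}. The root vectors are polynomials in the generators, since $l_i>\max(1,-a_{ij})$. So $\C\langle y\rangle/(s_{ij})$ surjects onto the dual of $\bU^+$. Under \eqref{eq:l}, the distinguished pre-Nichols algebra of Cartan type is defined by the Serre relations alone \cite[\S 4]{AA}. It has a PBW basis indexed by the positive roots \cite{Ang}. So the surjection is bijective.

Let $\cJ\subset\C\langle y_i:i\in I\rangle$ be the radical of Lusztig's bilinear form at $q$, and let $\fB$ be the quotient, which is the Nichols algebra. Define $\cJ'$ and $\fB'$ similarly for $I'$. The following is standard \cite[\S 1.2, Chapter 36]{Lus}.

\begin{enumerate}
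\item[(P2)] The ideal $\cJ$ is multigraded, is stable under reversal of words, and is the same for $q$ and $q^{-1}$. It is the ideal of relations among the $E_i$ in $u^+$, and among the $F_i$ in $u^-$. The pairing identifies $\fB\ot\fB'$ with the dual of $\bu^+$. The rules
\[
\partial_i(1)=0,\qquad \partial_i(y_kb)=\delta_{ik}b+q^{(\alpha_i,\alpha_k)}y_k\partial_i(b)
\]
define operators on $\fB$, and these operators satisfy the relations $\cJ$. We have $\partial_ib=0$ if and only if $\langle E_iu^+,b\rangle=0$.
\end{enumerate}

\section{Even lattices and their links}\label{sect:lattices}

Call a sublattice $\Lambda\subset\bX$ \emph{even} if $\Omega(\lambda,\lambda)=1$ for all $\lambda\in\Lambda$. Then $\Omega$ is alternating on $\Lambda$, and $\Omega^2=1$ on $\Lambda\times\Lambda$. Up to isomorphism, there is a unique twisted group algebra $\Ce[\Lambda]$ in which homogeneous elements satisfy
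\[
zw=\Omega(z,w)^{-1}wz .
\]
A \emph{link} of $\Lambda$ is a pair $(i,j)\in I\times I'$ with $\alpha_i+\alpha_j\in\Lambda$. The next lemma is where most of the restriction \eqref{eq:l} is used.

\begin{lemma}\label{lem:links}
Let $\Lambda$ be even.
\begin{enumerate}
\item[(a)] No simple root lies in $\Lambda$.
\item[(b)] If $\deg s_{ij}\in\Lambda$, then $(i,j)$ or $(j,i)$ is a link.
\item[(c)] For any links $(i,j)$ and $(k,m)$ we have $(\alpha_i,\alpha_k)=(\alpha_j,\alpha_m)$. So the links form the graph of an isometry between two sets of simple roots.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\Omega(\alpha_i,\alpha_i)=q_i^2\neq1$.

(b) For $\beta=\deg s_{ij}$ we have $\Omega(\beta,\beta)=q_i^{2(1-a_{ij})}q_j^2$. When $i$ and $j$ are in the same factor this is $q^{\pm2n}$, with $n=d_i(1-a_{ij})+d_j$. Here $n\in\{2,3\}$ in the simply-laced case, and $2\le n\le 7$ in general. So $\Omega(\beta,\beta)\neq1$.

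(c) For a link $(i,j)$, evenness gives $q^{2(d_i-d_j)}=1$, and hence $d_i=d_j$. This settles types $A_1$ and $G_2$. In the remaining types, $\Omega(\alpha_i+\alpha_j,\alpha_k+\alpha_m)^2=1$ says that $l$ divides $(\alpha_i,\alpha_k)-(\alpha_j,\alpha_m)$. This difference has absolute value at most $3$ in the simply-laced case, and at most $6$ otherwise. So it vanishes.
\end{proof}

For each link $(i,j)$ we fix a nonzero element $t_{ij}\in\Ce[\Lambda]$ of degree $-\alpha_i-\alpha_j$. By (c), these elements commute, and their degrees are linearly independent. So they can be rescaled independently by graded automorphisms of $\Ce[\Lambda]$.

\section{The standard algebras}\label{sect:standard}

\subsection{Borel algebras}

\begin{definition}
Let $H$ be $\bu^+$ or $\bU^+$. A \emph{Borel algebra} over $H$ is an algebra $R$, in $\cB$ or $\widetilde\cB$ respectively, whose invariants $R^H$ are isomorphic to $\Ce[\Lambda]$ for an even lattice $\Lambda$. If $H$ is not specified then $H=\bu^+$.

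The \emph{rank} of $R$ is its rank $\sum_{\lambda\in\bX/\Lambda}\dim R_\lambda$ as a right $R^H$-module. An \emph{$i$-th coordinate} is an element $y_i\in R$ of degree $-\alpha_i$ on which $H$ acts as in Section \ref{sect:dual}. We call $R$ \emph{transverse} if it has an $i$-th coordinate for every $i$.
\end{definition}

Coordinates are unique when they exist, by Lemma \ref{lem:links}(a).

\begin{lemma}\label{lem:borel}
\begin{enumerate}
\item[(a)] A Borel algebra over $\bu^+$ has rank at most $\dim\bu^+$.
\item[(b)] Let $R$ be a transverse Borel algebra over $H$. Any set of words in the $y_i$ which gives a basis for the graded dual of $H$ is a basis for $R$ as a right $R^H$-module. Furthermore
\begin{equation}\label{eq:zy}
zy_i=\Omega(z,\alpha_i)\,y_iz\quad\text{for homogeneous }z\in R^H .
\end{equation}
At a link $(i,j)$ the commutator $[y_i,y_j]$ is a multiple of $t_{ij}$, and all other Serre elements vanish in $R$.
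\end{enumerate}
\end{lemma}

\begin{proof}
Grade $H$ by height, and let $R_{\le n}$ be the subspace annihilated by $H_{>n}$. The action provides injections of right $R^H$-modules
\begin{equation}\label{eq:gr}
R_{\le n}/R_{\le n-1}\hookrightarrow\Hom_\C(H_n,R^H).
\end{equation}
This proves (a). If $w$ is a word of length $n$ in the coordinates and $z\in R^H$, then \eqref{eq:gr} sends $wz$ to $\langle-,w\rangle z$. The words span the graded dual of $H$, by (P1) and (P2), so the claim about bases follows.

The element $zy_i-\Omega(z,\alpha_i)y_iz$ lies in $R_{\leq 1}$ and is annihilated by each $E_j$. So it is invariant. The Serre elements are invariant as well. The remaining claims now follow from Lemma \ref{lem:links}(a) and (b), by considering degrees.
\end{proof}

The \emph{type} of a transverse Borel algebra is the pair $(\Lambda,S)$, where $S$ is the set of links with $[y_i,y_j]\ne0$. We can choose the identification $R^H=\Ce[\Lambda]$ so that
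\begin{equation}\label{eq:link}
[y_i,y_j]=\begin{cases}t_{ij}&(i,j)\in S\\ 0&\text{otherwise}\end{cases}\qquad(i\in I,\ j\in I').
\end{equation}

\subsection{Construction of $A(\Lambda,S)$}

Fix an even lattice $\Lambda$ and a set $S$ of its links. Define $A(\Lambda,S)$ to be the algebra generated by $\Ce[\Lambda]$ and the $y_i$, subject to \eqref{eq:zy}, \eqref{eq:link}, and the relations $\cJ$ and $\cJ'$.

These relations generate a $\bu^+$-stable ideal in the free product of $\C\langle y\rangle$ with the trivial module algebra $\Ce[\Lambda]$. So $A(\Lambda,S)$ is an algebra in $\cB$. For homogeneous $r$ put
\begin{equation}\label{eq:F}
F_i(r)=\frac{r\,y_i-\Omega(\alpha_i,r)^{-1}y_i\,r}{q_i-q_i^{-1}}.
\end{equation}

\begin{proposition}\label{prop:standard}
The algebra $A(\Lambda,S)$ is a transverse Borel algebra of type $(\Lambda,S)$. The operators \eqref{eq:F} make it a simple commutative algebra in $\cU$.
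\end{proposition}

\begin{proof}
Write $A=A(\Lambda,S)$. We first show that $A\ne0$, by letting it act on $\fB\ot\Ce[\Lambda]$. For $k\in I$, let $y_k$ act by left multiplication on $\fB$. Let $z\in\Ce[\Lambda]$ act by
\[
z(b\ot w)=\Omega(z,b)^{-1}b\ot zw.
\]
For $j\in I'$, let $y_j$ act by $-t_{ij}\partial_i$ if there is a link $(i,j)\in S$, and by zero otherwise.

The relations $\cJ$ hold, as does \eqref{eq:zy} for indices in $I$. For indices in $I'$, relation \eqref{eq:zy} follows from
\[
z\partial_i=\Omega(z,\alpha_i)^{-1}\partial_iz,\qquad zt_{ij}=\Omega(z,\alpha_i+\alpha_j)t_{ij}z .
\]
Relation \eqref{eq:link} follows from
\[
\partial_iy_k=\delta_{ik}+q^{(\alpha_i,\alpha_k)}y_k\partial_i,\qquad t_{ij}y_k=q^{-(\alpha_i,\alpha_k)}y_kt_{ij}.
\]
For $\cJ'$, note that the $t$'s commute, and that $t_{km}\partial_i=q^{(\alpha_i,\alpha_k)}\partial_it_{km}$, with an exponent which is symmetric in $i$ and $k$. So a word in the operators $t_{ij}\partial_i$ equals the corresponding word in the $\partial_i$, multiplied by a factor which depends only on the multidegree. The relations $\cJ'$ now follow from (P2) and Lemma \ref{lem:links}(c).

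Since $A\neq0$ and the homogeneous elements of $\Ce[\Lambda]$ are invertible, $\Ce[\Lambda]$ embeds in $A$. The relations show that $A$ is spanned by $\fB\cdot\fB'\cdot\Ce[\Lambda]$. Consider a nonzero element of $\fB\ot\fB'\ot\Ce[\Lambda]$ whose top degree in the $y_i$ is $n$. By (P2), some element of $\bu^+$ of height $n$ sends its image in $A$ to a nonzero element of $\Ce[\Lambda]$. So $A=\fB\ot\fB'\ot\Ce[\Lambda]$, and the invariants are exactly $\Ce[\Lambda]$. This proves the first statement.

From \eqref{eq:F} and the rule $E_j(rs)=E_j(r)s+\Omega(\alpha_j,r)rE_j(s)$ one reads off
\[
F_i(rs)=F_i(r)K_i^{-1}(s)+rF_i(s),\qquad [E_j,F_i]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}} .
\]
For the relations among the $F_i$, write $F_i=-(q_i-q_i^{-1})^{-1}\ad(y_i)K_i^{-1}$, where
\[
\ad(y_i)(r)=y_ir-\Omega(\alpha_i,r)\,r\,y_i .
\]
This is the adjoint action of the braided Hopf algebra $\fB$, or $\fB'$, along its algebra map to $A$. So the $\ad(y_i)$ satisfy $\cJ$ and $\cJ'$. For $i\in I$ and $j\in I'$, the commutator $[\ad y_i,\ad y_j]$ is the operator $r\mapsto tr-\Omega(t,r)^{-1}rt$, where $t=[y_i,y_j]$. This operator vanishes, because
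\begin{equation}\label{eq:zr}
zr=\Omega(z,r)^{-1}rz\quad\text{for all homogeneous }z\in\Ce[\Lambda],\ r\in A.
\end{equation}
A word in the $F_i$ differs from the same word in the $\ad(y_i)$ by a factor which depends only on the multidegree and on the weight of the argument. So the $F_i$ satisfy the relations of $\bu^-$, and $A$ is an algebra in $\cU$.

Commutativity is the equation $rs=m\,c(r\ot s)$, where $m$ is the product. For $r\in\Ce[\Lambda]$ this is \eqref{eq:zr}, and for $r=y_i$ it is \eqref{eq:F}. If it holds for all $r$ in two $\bu^+$-submodules, then by the hexagon identity it holds for all $r$ in their product. So $A$ is commutative. Finally, a nonzero ideal contains a nonzero homogeneous $\bu^+$-invariant, and such an element is a unit.
\end{proof}

Suppose that $\Lambda\supset\bX^{\M}$. Then $\bu$ acts trivially on the subalgebra $\Ce[\bX^{\M}]\cong\cO(\bT^\vee)$. So, by (N2), $A(\Lambda,S)$ is a simple commutative algebra in $\cD$, with
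\begin{equation}\label{eq:dim}
\FPdim A(\Lambda,S)=(\dim u^+)^2\,[\Lambda:\bX^{\M}].
\end{equation}
A different identification with $\cO(\bT^\vee)$ changes this algebra by the action of an element of $\bT^\vee$.

\subsection{The left part of $A(\Lambda,S)$}

The \emph{left part} of an object of $\cD$ is its largest subobject in $\cC\boxtimes\mathbf1$.

\begin{lemma}\label{lem:left}
Suppose $\Lambda\supset\bX^{\M}$. Put $\Lambda_1=\Lambda\cap(X\oplus0)$, and let $\Sigma\subset I$ be the set of indices which occur in $S$. Then $(\Lambda_1,\Sigma)$ satisfies \eqref{eq:par}, and the left part of $A(\Lambda,S)$ is the algebra
\[
\Big(\bigcap_{i\in\Sigma}\ker\partial_i\Big)\ot\Ce[\Lambda_1]\ \cong\ B(\Lambda_1,\Sigma).
\]
For fixed $\Lambda$, its dimension strictly decreases when $S$ is enlarged.
\end{lemma}

\begin{proof}
Condition \eqref{eq:par} follows from the evenness of $\Lambda$. The left part is spanned by the vectors which have weight in $X\oplus X^{\M}$ and are annihilated by $E_j$ and $F_j$ for all $j\in I'$. The joint kernel of these $E_j$ is $\fB\ot\Ce[\Lambda]$.

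Take $b\in\fB$, and take $z$ of weight in $X\oplus X^{\M}$. Then $\Omega(\alpha_j,z)=\pm1$, and so $\ad(y_j)(bz)=[y_j,b]z$. By induction on the degree of $b$, we have $[y_j,b]=-t_{ij}\partial_i(b)$ if $(i,j)\in S$, and $[y_j,b]=0$ if $j$ does not occur in $S$. This gives the displayed formula for the left part.

The projection $\fB\ot\Ce[\Lambda_1]\to\Ce[\Lambda_1]$ which kills the $y_i$ is an algebra map, and it annihilates the image of each $F_i$. Its adjoint $bz\mapsto\langle-,b\rangle z$ is an isomorphism onto $B(\Lambda_1,\emptyset)=\Hom(u^+,\Ce[\Lambda_1])$. The subalgebra $B(\Lambda_1,\Sigma)$ consists of the functions which vanish on $E_iu^+$ for $i\in\Sigma$. By (P2), this is the displayed subspace.

The last statement holds because $y_k$ lies in this subspace exactly when $k\notin\Sigma$.
\end{proof}

\section{A Nullstellensatz for commutative algebras}

This section is devoted to the following result. It does not use the admissibility of $X$.

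\begin{theorem}\label{thm:null}
Let $\cA$ be a nonzero commutative algebra in $\Rep\bG_q$, of countable dimension. Then there is an even lattice $\Lambda$, a set $S$ of its links, and a homomorphism $\cA\to A(\Lambda,S)$ of algebras in $\cU$.
\end{theorem}

We fix such an $\cA$ for the rest of the section.

\subsection{Borel points}

Let $R$ be an algebra in $\cB$, $\cP_i$, or $\widetilde\cB$. An algebra map $f:\cA\to R$ in that category is \emph{central} if
\begin{equation}\label{eq:central}
r\,f(a)=m\,(f\ot1)\,c_{R,\cA}(r\ot a)\quad\text{for all }r\in R,\ a\in\cA .
\end{equation}
The identity of $\cA$ is central. A central map followed by a surjection of algebras in $\cB$ is again central. A \emph{Borel point} of $\cA$ is a central map to a Borel algebra over $\bu^+$.

\begin{lemma}\label{lem:exist}
The algebra $\cA$ has a Borel point.
\end{lemma}

\begin{proof}
Let $R$ be the quotient of $\cA$ by an ideal which is maximal among the proper, graded, $\bu^+$-stable, two-sided ideals. The projection is central.

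Let $z\in R$ be a nonzero homogeneous invariant. Then \eqref{eq:central} gives $zr=\Omega(z,r)^{-1}rz$ for all homogeneous $r$. So $Rz=zR$ is a nonzero $\bu^+$-stable ideal, and $z$ is invertible. Its inverse is invariant, and taking $r=z$ shows that $\Omega(z,z)=1$.

The invariants of degree $0$ form a field extension of $\C$ of countable dimension, so they are equal to $\C$. Hence the invariants of $R$ are $\Ce[\Lambda]$, for an even lattice $\Lambda$.
\end{proof}

The restriction functors from $\cP_i$ and $\widetilde\cB$ to $\cB$ are monoidal, and they have right adjoints $\Coind$. So $\Coind$ takes algebras to algebras, and the counit $\ev:\Coind R\to R$ is an algebra map.

\begin{lemma}\label{lem:coind}
If $f:\cA\to R$ is a central map in $\cB$, then its adjoint $\cA\to\Coind R$ is central.
\end{lemma}

\begin{proof}
Both sides of \eqref{eq:central} are morphisms $\Coind R\ot\cA\to\Coind R$ in $\cP_i$, respectively $\widetilde\cB$. By adjunction it suffices to compare their composites with $\ev$. These composites agree, by the naturality of $c$ and the centrality of $f$.
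\end{proof}

\subsection{Reflecting a Borel point}

Fix $i$, and write $\cP=\cP_i$, $\bp=\bp_i$, and $s$ for the reflection in $\alpha_i$. Let $\tau$ denote Lusztig's symmetry $T''_{i,1}$, acting both on modules and on the modified quantum group. We need the following properties \cite[5.3.4, \S 37.1, \S 41.1, \S 41.2]{Lus}.

For $V$ and $W$ in $\Rep\bG_q$, the operator $\tau$ maps $V_\lambda$ bijectively to $V_{s\lambda}$, it commutes with morphisms, and
\begin{equation}\label{eq:tau}
\tau(xv)=\tau(x)\tau(v),\qquad \tau\big(L(v\ot w)\big)=\tau v\ot\tau w .
\end{equation}
Here $L=1+\sum_{0<n<l_i}c_nF_i^n\ot E_i^n$ is the rank one quasi-$R$-matrix. The automorphisms $\tau^{\pm1}$ exchange $E_i$ and $F_i$, up to toral factors. They send each $E_j$ with $j\ne i$ into $\bu^+$, since $l_i>-a_{ij}$. So they preserve $\bp$.

For $M$ in $\cP$ or $\cU$, define $M^\tau$ by $(M^\tau)_\lambda=M_{s\lambda}$, with $x$ acting through $\tau^{-1}(x)$. For $V$ in $\Rep\bG_q$, the map $\tau:V^\tau\to V$ is an isomorphism in $\cU$.

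The maps $L:M^\tau\ot N^\tau\to(M\ot N)^\tau$ make $(-)^\tau$ a monoidal functor on $\cP$, and they satisfy
\begin{equation}\label{eq:Lc}
L\circ c_{M^\tau,V^\tau}=c_{M,V}\circ L\qquad(M\in\cP,\ V\in\Rep\bG_q).
\end{equation}
Indeed, when all of the modules are in $\Rep\bG_q$ these identities follow from \eqref{eq:tau} and naturality. For instance, $\tau$ carries both sides of \eqref{eq:Lc} to $c_{M,V}(\tau\ot\tau)$. The identities involve only the action of $\bp$ on $M$ and $N$, so they hold in general by Section \ref{sect:double}.

\begin{proposition}\label{prop:reflect}
Suppose $f:\cA\to R$ is a Borel point, and that $R$ has no $i$-th coordinate. Then $\cA$ has a Borel point whose rank is $l_i$ times the rank of $R$.
\end{proposition}

\begin{proof}
Let $f':\cA\to R'=\Coind R$ be the adjoint map in $\cP$, and put $R''=(R')^\tau$. This is an algebra with product $m\circ L$. By \eqref{eq:tau}, the map $\tau:\cA^\tau\to\cA$ is an isomorphism of algebras. By Lemma \ref{lem:coind} and \eqref{eq:Lc}, the map $f'\tau^{-1}:\cA\to R''$ is central. It remains to find the invariants and the rank of $R''$.

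We have $R'_\lambda=\Hom_\cB(\bp1_\lambda,R)$, with action $(x\varphi)(x')=\varphi(x'x)$ and counit $\ev\varphi=\varphi(1_\lambda)$. The triangular decomposition gives
\begin{equation}\label{eq:pbw}
\bp1_\lambda=\bigoplus_{0\le k<l_i}\bu^+F_i^k1_\lambda=\bigoplus_{0\le k<l_i}F_i^k\bu^+1_\lambda .
\end{equation}
Let $N_\lambda\subset\bp1_\lambda$ be the span of the homogeneous elements whose degree, in the root lattice, is not a multiple of $\alpha_i$. The second decomposition in \eqref{eq:pbw} shows that
\[
\sum_j\bp E_j1_{s\lambda}=N_{s\lambda}+\bp E_i1_{s\lambda}.
\]
The automorphism $\tau^{-1}$ carries this left ideal onto $N_\lambda+\bp F_i1_\lambda$. So $\varphi\in R'_\lambda$ is $\bu^+$-invariant in $R''$ if and only if it vanishes on $N_\lambda+\bp F_i1_\lambda$. By the first decomposition in \eqref{eq:pbw}, $\ev$ therefore identifies the invariants of $R''$ with
\[
R^{(i)}=\{r\in R:\ xr=0\text{ for all homogeneous }x\in\bu^+\text{ with }\deg x\notin\mathbb Z\alpha_i\}.
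\]

We claim that $R^{(i)}=R^{\bu^+}$. If not, take a homogeneous $r\in R^{(i)}$ with $E_ir\neq0$, and let $k\geq1$ be maximal such that $z=E_i^kr$ is nonzero. Then $z$ is invariant, and hence invertible. The element $(E_i^{k-1}r)z^{-1}$ is then an $i$-th coordinate, contrary to our assumption.

The invariants of $R''$ are annihilated by the original operator $F_i$, so $L$ acts trivially on their tensor products. Hence $\ev$ is multiplicative on them. If $R^{\bu^+}=\Ce[\Lambda]$, then the $s$-invariance of $\Omega$ shows that the invariants of $R''$ are $\Ce[s\Lambda]$. So $R''$ is a Borel algebra. Finally, \eqref{eq:pbw} gives $\dim R'_\lambda=\sum_{k<l_i}\dim R_{\lambda-k\alpha_i}$. Summing over $\lambda\in\bX/\Lambda$ gives the rank.
\end{proof}

\subsection{Removing the continuous parameters}

A transverse Borel algebra is not determined by its type, since the powers of the root vectors can take many values in it. This ambiguity disappears after coinduction to $\bU^+$.

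\begin{proposition}\label{prop:straighten}
Suppose $\cA$ has a Borel point $f:\cA\to R$ with $R$ transverse of type $(\Lambda,S)$. Then there is a homomorphism $\cA\to A(\Lambda,S)$ of algebras in $\cU$.
\end{proposition}

\begin{proof}
Let $\tilde f:\cA\to\widetilde R=\Coind R$ be the adjoint map in $\widetilde\cB$. It is central by Lemma \ref{lem:coind}. By adjunction, $\ev$ identifies the $\bU^+$-invariants of $\widetilde R$ with the $\bu^+$-invariants of $R$.

The submodule $\C1\oplus\C y_i\subset R$ is the restriction of a $\bU^+$-module, so its inclusion lifts to $\widetilde R$. Thus $\widetilde R$ is a transverse Borel algebra over $\bU^+$. It has type $(\Lambda,S)$, because $\ev$ preserves coordinates.

By Lemma \ref{lem:borel}(b), $\widetilde R$ is generated by $\Ce[\Lambda]$ and its coordinates. These generators satisfy \eqref{eq:zy}, \eqref{eq:link}, and the Serre relations within each factor.

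We claim that these relations present $\widetilde R$. Choose a set of words which gives a basis of $\C\langle y\rangle/(s_{ij})$. By induction on length, these words span the abstractly presented algebra as a right $\Ce[\Lambda]$-module. By (P1) and Lemma \ref{lem:borel}(b), they are a basis of $\widetilde R$. This proves the claim.

The same relations hold in $A(\Lambda,S)$. So there is a graded algebra surjection $\pi:\widetilde R\to A(\Lambda,S)$ which fixes the generators. It commutes with the $E_j$, because it does so on generators. Hence $h=\pi\tilde f$ is a central map in $\cB$.

Now evaluate \eqref{eq:central} at $r=y_i$. By \eqref{eq:c} we obtain
\[
y_i\,h(a)=\Omega(\alpha_i,a)\big(h(a)\,y_i-(q_i-q_i^{-1})\,h(F_ia)\big).
\]
Comparison with \eqref{eq:F} gives $h(F_ia)=F_ih(a)$. So $h$ is a morphism in $\cU$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:null}]
Borel points exist by Lemma \ref{lem:exist}, and their ranks are bounded by Lemma \ref{lem:borel}(a). Choose one of maximal rank. Since each $l_i\geq2$, Proposition \ref{prop:reflect} shows that it is transverse. Now apply Proposition \ref{prop:straighten}.
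\end{proof}

\section{The classification}

By (N1), a commutative algebra $A$ in $\cD$ is a commutative algebra $\cA$ in $\Rep\bG_q$ with an algebra map $\cO\to\cA$, under which $\cA$ is finitely presented. The conjugates $gA$, for $g\in\bG^\vee$, have the same underlying algebra $\cA$. Only the map from $\cO$ is translated.

\subsection{Normal forms}

\begin{lemma}\label{lem:descend}
Let $A$ and $\cA$ be as above, and let $h:\cA\to A(\Lambda,S)$ be a homomorphism in $\cU$. Then $\Lambda\supset\bX^{\M}$, and for some $g\in\bG^\vee$ the map $h$ induces a homomorphism $gA\to A(\Lambda,S)$ of algebras in $\cD$.
\end{lemma}

\begin{proof}
The algebra $\bu$ acts trivially on $\cO$, and the weights of $\cO$ lie in $\bX^{\M}$. So $h$ restricts to a graded algebra map $\cO\to\C[\Lambda\cap\bX^{\M}]$. Composing with a character of the target gives a point of $\bG^\vee$. Every weight space of $\cO$ contains a function which is nonzero at this point, and hence $\bX^{\M}\subset\Lambda$.

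Thus $h|_\cO$ corresponds to a $\bT^\vee$-equivariant map $\bT^\vee\to\bG^\vee$. Any such map is a translate of the inclusion. After replacing $A$ by a conjugate, we may assume that $h|_\cO$ is the restriction map $\cO\to\cO(\bT^\vee)$. Then $h$ factors through $\cA\ot_\cO\cO(\bT^\vee)$, and we apply (N2).
\end{proof}

\begin{proposition}\label{prop:normal}
For a Lagrangian lattice $\Lambda$, each $A(\Lambda,S)$ is a Lagrangian algebra. Every Lagrangian algebra in $\cD$ is $\bG^\vee$-conjugate to one of these.
\end{proposition}

\begin{proof}
The pairing $\Omega^2$ is non-degenerate on $\bX/\bX^{\M}$, and an even lattice $\Lambda\supset\bX^{\M}$ is isotropic for it. So $[\Lambda:\bX^{\M}]\le[X:X^{\M}]$, with equality exactly when $\Lambda$ is Lagrangian. By \eqref{eq:dim} and (N2) we have $\FPdim A(\Lambda,S)\le\FPdim\cC$, with equality in the same case. This proves the first statement.

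Now let $A$ be Lagrangian. The algebra $\cA$ is finite over $\cO$, so it has countable dimension. Theorem \ref{thm:null} and Lemma \ref{lem:descend} provide a homomorphism $gA\to A(\Lambda,S)$. It is injective, since $A$ is simple. By the above inequality it is an isomorphism, and $\Lambda$ is Lagrangian.
\end{proof}

\subsection{Distinguishing the orbits}

\begin{proposition}\label{prop:distinct}
Let $\Lambda$ and $\Lambda'$ be Lagrangian lattices. If $A(\Lambda,S)$ and $A(\Lambda',S')$ are $\bG^\vee$-conjugate, then $\Lambda=\Lambda'$ and $S=S'$.
\end{proposition}

\begin{proof}
Let $\cA$ be their common underlying algebra in $\Rep\bG_q$. The weight zero subalgebra $\cO_0\subset\cO$ is the algebra of functions on the quotient $Y$ of $\bG^\vee$ by $\bT^\vee$, which is an irreducible variety. By (N1), the weight spaces of $\cA$ are vector bundles on $Y$. The product and the $E_i$ are $\cO_0$-linear.

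The fibers $\cA_x$, for $x\in Y$, are the algebras in $\cU$ which correspond under (N2) to the conjugates of $A(\Lambda,S)$. Each fiber has invertible central elements, in the braided sense, in all degrees from $\bX^{\M}$. So in the following argument only finitely many weights need to be considered.

We claim that if $\cA_x$ is a transverse Borel algebra of type $(\Lambda,S)$, then every fiber near $x$ is a transverse Borel algebra of some type $(\Lambda,S'')$ with $S''\supset S$.

By semicontinuity, the invariants of a nearby fiber have dimension at most $1$ in each weight from $\Lambda$, and they vanish in all other weights. The injections \eqref{eq:gr} exist for any $\bu^+$-module, and every fiber has rank $[\Lambda:\bX^{\M}]\dim\bu^+$ over $\C[\bX^{\M}]$. So, near $x$, the invariants have dimension exactly $1$ in each weight from $\Lambda$, and the maps \eqref{eq:gr} are bijective.

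The invariants of weight $\lambda\in\Lambda$ therefore form a line bundle near $x$. The product of the line bundles for $\lambda$ and $-\lambda$ is nonzero at $x$, and hence near $x$. So the nearby fibers are Borel algebras with lattice $\Lambda$. They are transverse, by the bijectivity of \eqref{eq:gr} at $n=1$.

In each of these fibers, the coordinate $y_i$ is the unique solution to the linear system $E_jy_i=\delta_{ij}$. So it is a regular section near $x$. The condition $[y_i,y_j]\ne0$ is then open, and the claim follows.

Apply the claim at a point with fiber $A(\Lambda,S)$, and at a point with fiber $A(\Lambda',S')$. The two neighborhoods meet, since $Y$ is irreducible. So $\Lambda=\Lambda'$, and some fiber has type $(\Lambda,S'')$ with $S''\supset S\cup S'$.

The projection to this fiber is a transverse Borel point of $\cA$. By Proposition \ref{prop:straighten} and Lemma \ref{lem:descend}, some conjugate of $A(\Lambda,S)$ maps to $A(\Lambda,S'')$. This map is an isomorphism, by simplicity and \eqref{eq:dim}. The action of $\bG^\vee$ preserves $\cC\boxtimes\mathbf1$, so it preserves the dimensions of left parts. Lemma \ref{lem:left} now gives $S=S''$, and in the same way $S'=S''$.
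\end{proof}

\subsection{Proofs of Theorems \ref{thm:modules} and \ref{thm:algebras}}\label{sect:proofs}

\begin{proof}[Proof of Theorem \ref{thm:modules}]
By Proposition \ref{prop:lag}(a), we must find the $\bG^\vee$-orbits of Lagrangian algebras in $\cD$. Propositions \ref{prop:normal} and \ref{prop:distinct} say that the $A(\Lambda,S)$, with $\Lambda$ Lagrangian, form a complete and irredundant set of representatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebras}]
Let $B$ be a simple commutative algebra in $\cC$. By Proposition \ref{prop:lag}(b), it is the left part of the Lagrangian algebra $Z(\cC_B)$. By Proposition \ref{prop:normal}, this Lagrangian algebra is $(g,g')A(\Lambda,S)$ for some $g,g'\in G^\vee$. So $B\cong gB(\Lambda_1,\Sigma)$, by Lemma \ref{lem:left}.

Conversely, suppose $(\Lambda_1,\Sigma)$ satisfies \eqref{eq:par}. Let $\Lambda_1^\perp\subset X$ be the orthogonal complement of $\Lambda_1$ for the pairing $q^{2(-,-)}$. The lattice
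\[
\Lambda=\{\lambda\oplus\mu:\ \lambda,\mu\in\Lambda_1^\perp,\ \lambda-\mu\in\Lambda_1\}
\]
is even, contains $\bX^{\M}$, and meets $X\oplus0$ in $\Lambda_1$. It contains $\alpha\oplus\alpha$ for each $\alpha\in\Sigma$. Let $S$ be the set of these links.

Then $B(\Lambda_1,\Sigma)$ is the left part of $A(\Lambda,S)$, so it is a commutative algebra in $\cC$. It is simple because its nonzero homogeneous $u^+$-invariants are units.
\end{proof}

\section{The simply-laced case and the triplet category}

Let $G$ be simply-connected and simply-laced. Take $q=e^{\pi\sqrt{-1}/p}$, where $p\geq2$ in type $A_1$, and $p\geq4$ is even otherwise. Then $X^{\M}=pQ$. After rescaling by $1/\sqrt p$, the Lagrangian lattices become the even unimodular overlattices of
\[
\sqrt p\,Q\ \oplus\ \sqrt p\,Q(-1),
\]
where $(-1)$ indicates that the form is negated. The links are the vectors $(\alpha\oplus\beta)/\sqrt p$ which lie in the overlattice.

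For $G=\mathrm{SL}_2$, the overlattice is a hyperbolic plane with isotropic basis $e,f$. Up to the symmetries of this plane, the generators of the two summands are $me+nf$ and $me-nf$, for a unique factorization $p=mn$ into positive integers. The only candidate for a link is $(2/n)e$, and it lies in the lattice exactly when $n$ divides $2$.

Let $d(p)$ be the number of divisors of $p$. Theorem \ref{thm:modules} says that the indecomposable exact module categories over the triplet category $\rep u^{\M}_q(\mathrm{SL}_2)$ form $d(p)+1$ orbits under $\mathrm{PSL}_2\times\mathrm{PSL}_2$ when $p$ is odd, and $d(p)+2$ orbits when $p$ is even.

\appendix

\section{Details on full centers}\label{sect:A}

\begin{proof}[Proof of Proposition \ref{prop:lag}]
Let $\cM$ be an indecomposable exact module category. Its dual $\cC^*_\cM$ is a finite tensor category with $\FPdim\cC^*_\cM=\FPdim\cC$. The functor $Z(\cC)\to\cC_\cM^*$, $V\mapsto V\ot-$, is an equivalence onto the center of $\cC^*_\cM$ followed by the forgetful functor \cite{EO,Sh2}. The full center $Z(\cM)$ is the value of its right adjoint at the unit.

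This is a commutative algebra, and its category of modules in $Z(\cC)$ is $\cC_\cM^*$ \cite[Proposition 6.1]{BN}. So $Z(\cM)$ is simple, and its dimension is $\FPdim Z(\cC)/\FPdim\cC_\cM^*=\FPdim\cC$. That is, $Z(\cM)$ is Lagrangian.

Suppose $\cM=\cC_R$. Then the adjunction identifies morphisms $V\to Z(\cM)$ in $Z(\cC)$ with morphisms $V\to R$ in $\cC$ which are central with respect to the half-braiding of $V$. Algebra maps correspond to algebra maps \cite{Dav}.

\emph{Injectivity in} (a). The action functor $\cC\to\Rex(\cM)$ has an exact and faithful right adjoint, which sends the identity functor to the underlying algebra of $Z(\cM)$ \cite[\S 3]{Sh2}. By the Barr--Beck theorem we obtain equivalences of left $\cC$-module categories
\[
\cC_{Z(\cM)}\simeq\Rex(\cM)\simeq\cM\boxtimes\cM^{\mathrm{op}}.
\]
Consider the nonzero additive subcategories which are closed under subquotients and under the action of $\cC$. Any nonzero object of $\cM$ generates $\cM$ under these operations \cite{EO}. So the minimal such subcategories are the $\cM\boxtimes m$, with $m$ simple. Each of them is equivalent to $\cM$. Hence $Z(\cM)$ determines $\cM$.

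\emph{Surjectivity in} (a). Let $A$ be Lagrangian, and let $R$ be a simple quotient of its underlying algebra in $\cC$. The projection $A\to R$ is central, since $A$ is commutative. So it lifts to an algebra map $A\to Z(\cC_R)$. This map is injective because $A$ is simple, and it is then an isomorphism because the dimensions agree.

(b) Since $B$ is commutative, every morphism $V\to B$ in $\cC$ is central with respect to the braiding. So
\[
\Hom(V\boxtimes\mathbf1,Z(\cC_B))=\Hom_\cC(V,B),
\]
naturally in $V$. The identity of $B$ therefore lifts to an algebra map $B\boxtimes\mathbf1\to Z(\cC_B)$, which is an isomorphism onto the largest subobject in $\cC\boxtimes\mathbf1$.
\end{proof}

\end{document}
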